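\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[section]

\begin{document}

\title{Nowhere-zero $(4+\varepsilon)$-flows on graphs with large cyclic connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jaeger and Swart conjectured in 1980 that every cyclically 7-edge-connected cubic graph has circular flow number at most 4. It has been open whether any fixed cyclic connectivity forces a value smaller than 5. We prove the asymptotic form of their conjecture: every cyclically $k$-edge-connected graph with minimum degree at least 3 has circular flow number at most $4+O(1/\log k)$.
\end{abstract}

\section{Introduction}

For a real number $r\geq 2$, a nowhere-zero $r$-flow on a graph $G$ consists of an orientation and edge values in $[1,r-1]$ such that inflow equals outflow at each vertex. The least such $r$ is the {\it circular flow number} $F_c(G)$ of Goddyn, Tarsi and Zhang \cite{GTZ}. Seymour's theorem \cite{Seymour} gives $F_c(G)\leq 6$ for all bridgeless graphs. For a cubic graph the value is 3 if the graph is bipartite, 4 if it is 3-edge-colorable but not bipartite, and larger than 4 otherwise, see \cite{Steffen01}.

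Graphs are finite and loopless, and they may have parallel edges. A connected graph with two disjoint circuits is {\it cyclically $k$-edge-connected} if every edge-cut with fewer than $k$ edges has a side which induces a forest.

\begin{conjecture}[\cite{JS}] \label{JSC}
If $G$ is a cyclically 7-edge-connected cubic graph, then $F_c(G)\leq 4$.
\end{conjecture}

The conjecture is open with any constant in place of 7. Mohar proposed that $F_c(G)<5$ holds for every snark other than the Petersen graph. M\'a\v{c}ajov\'a and Raspaud \cite{MR} refuted this with cyclically 4-edge-connected graphs, and Esperet, Mazzuoccolo and Tarsi \cite{EMT} found many more. Luko\v{t}ka and \v{S}koviera \cite{LS} showed that every rational number between 4 and 5 is the circular flow number of a snark. This leaves the question whether, for a given $r\in(4,5]$, cubic graphs with $F_c(G)\geq r$ can have arbitrarily large cyclic connectivity.

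To our knowledge the question has not been answered for any such $r$. The closest results give $F_c(G)\leq 5$, and they involve the oddness $\omega(G)$, the least number of odd circuits in a 2-factor. Steffen \cite{Steffen10} proved this bound when the cyclic connectivity is at least $\frac52\omega(G)-3$. Mazzuoccolo and Steffen \cite{MS} proved it for cyclically 6-edge-connected cubic graphs with $\omega(G)\leq 4$. Our main theorem answers the question for every $r>4$, with no assumption on the oddness. Logarithms have base 2.

\begin{theorem} \label{main}
There is a constant $C$ such that every cyclically $k$-edge-connected cubic graph $G$ with $k\geq 2$ and girth $g$ satisfies
$$F_c(G)\leq 4+\frac{C}{k}+\frac{C}{\log g}.$$
\end{theorem}

Since $g\geq k$, the bound tends to 4 as $k$ grows. This conclusion extends to arbitrary degrees.

\begin{theorem} \label{general}
There is a constant $C'$ such that every cyclically $k$-edge-connected graph $G$ with $k\geq 2$ and minimum degree at least 3 satisfies $F_c(G)\leq 4+C'/\log k$.
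\end{theorem}

The limit 4 is best possible because of the non-bipartite cubic graphs. We do not remove the error term, so Conjecture \ref{JSC} itself remains open. Kaiser, Kr\'al' and \v{S}krekovski \cite{KKS} proved an analogous result for the circular chromatic index, where large girth suffices. For flows it does not. Replace each vertex of the Petersen graph by a 3-connected cubic graph of large girth with one vertex deleted. The resulting graph has large girth and circular flow number at least 5.

We use the strategy of \cite{MS,Steffen10}. A 2-factor yields a 2-coloring of the vertices, the colors are switched along paths, and the switches are chosen so that no edge-cut prevents the coloring from being a balanced valuation. In \cite{MS} there is one switch, and it is chosen by comparing two bad cuts. We build many switches and choose them all at once. For this we use the modulo orientation theorem of Lov\'asz, Thomassen, Wu and Zhang \cite{LTWZ} and the recent proof of the Koml\'os conjecture \cite{GFL,KL}.

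\section{Balanced valuations and transports}

Let $G$ be a connected graph with vertex set $V$. For $X\subseteq V$ let $\partial_G(X)$ be the set of edges between $X$ and $V\setminus X$. For $b\colon V\to\mathbb{R}$ put $b(X)=\sum_{v\in X}b(v)$. A {\it distribution} is a nonnegative function $\mu$ with $\mu(V)=1$, and $1_v$ is the distribution concentrated at $v$. A {\it coloring} is any function $\chi\colon V\to\{-1,1\}$.

Fix a reference orientation. A {\it transport} is any vector $\varphi\in\mathbb{R}^{E(G)}$, where a negative value is read as an amount sent against the orientation. Let $\delta\varphi(v)$ be the net amount which leaves $v$. Thus $\delta$ is the oriented incidence matrix. For $b$ with $b(V)=0$ put
$$\|b\|_G=\min\{\|\varphi\|_\infty : \delta\varphi=b\}.$$
This is a norm, and $|b(X)|\leq \|b\|_G\,|\partial_G(X)|$ for all $X$. Any bound on $\|b\|_G$ includes the assertion that $b(V)=0$.

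A function $f$ with $|f(X)|\leq|\partial_G(X)|$ for all $X$ is a {\it balanced valuation}. We need Jaeger's theorem for real $r$, see also \cite{Steffen01}.

\begin{theorem}[\cite{Jaeger}] \label{thmJ}
Let $r>2$. A cubic graph has a nowhere-zero $r$-flow if and only if it has a balanced valuation with values $\pm\frac{r}{r-2}$.
\end{theorem}

In particular, for a coloring $\chi$ of a cubic graph $G$ and $0\leq\varepsilon<1$,
\begin{equation} \label{criterion}
\|2\chi\|_G\leq 1+\varepsilon \quad\mbox{implies}\quad F_c(G)\leq \frac{4}{1-\varepsilon}.
\end{equation}

Let $m$ be a positive integer and $G$ a bridgeless cubic graph of girth larger than $2m$. Let ${\cal F}_1$ be a 1-factor and ${\cal F}_2$ the complementary 2-factor. Direct each circuit of ${\cal F}_2$, so that every vertex has a successor. The {\it tail} of a vertex $x$ is the path $x_0x_1\dots x_{2m}$ in which $x_0=x$, each edge $x_{2j}x_{2j+1}$ is in ${\cal F}_1$, and $x_{2j+2}$ is the successor of $x_{2j+1}$. Let $\nu_x$ be the uniform distribution on $\{x_2,x_4,\dots,x_{2m}\}$.

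\begin{definition}
Let $\chi$ be a coloring and $c\in\{-1,1\}$. A vertex $x$ is \textbf{$c$-open} if $\chi(x_i)=(-1)^ic$ for $1\leq i\leq 2m$. A \textbf{defect} is an end of a monochromatic edge of ${\cal F}_2$. The coloring is \textbf{admissible} if the monochromatic edges of ${\cal F}_2$ form a matching, every defect $x$ is $\chi(x)$-open, and the tails of the defects are pairwise disjoint.
\end{definition}

\begin{lemma} \label{tails}
If $\chi$ is an admissible coloring and $D$ is its set of defects, then
$\|2\chi-\sum_{x\in D}\chi(x)\nu_x\|_G\leq 1$.
\end{lemma}
{\it Proof.} Let $\varphi$ send one unit along each bichromatic edge of ${\cal F}_2$, from color $1$ to color $-1$. Then $\delta\varphi=2\chi-\sum_{x\in D}\chi(x)1_x$. Let $\tau_x$ send $1-j/m$ along $x_{2j}x_{2j+1}x_{2j+2}$, for $0\leq j<m$. Then $\delta\tau_x=1_x-\nu_x$. Hence $\psi=\varphi+\sum_{x\in D}\chi(x)\tau_x$ satisfies $\delta\psi=2\chi-\sum_{x\in D}\chi(x)\nu_x$.

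On the tail of a defect of color $c$, the transport $\psi$ sends $c(1-j/m)$ from $x_{2j}$ to $x_{2j+1}$, and it sends $-c+c(1-j/m)$ from $x_{2j+1}$ to $x_{2j+2}$. Off these tails it agrees with $\varphi$. Thus $\|\psi\|_\infty\leq 1$. $\square$

\medskip
The next two lemmas turn real amounts into integers. They rest on the following theorems.

\begin{theorem}[\cite{LTWZ}] \label{thmLTWZ}
Let $p\geq 3$ be odd and let $H$ be a $(3p-3)$-edge-connected graph. For every $\beta\colon V(H)\to\mathbb{Z}_p$ with sum zero, $H$ has an orientation with $d^+(v)-d^-(v)\equiv\beta(v) \pmod p$ for all $v$.
\end{theorem}

\begin{theorem}[\cite{GFL}, {\cite[Theorem 1.2]{KL}}] \label{thmK}
If $v_1,\dots,v_n\in\mathbb{R}^d$ satisfy $\|v_i\|_2\leq 1$, then there are signs $\sigma_i\in\{-1,1\}$ with $\|\sum_i\sigma_iv_i\|_\infty\leq 36$.
\end{theorem}

The first lemma is a version of Theorem \ref{thmLTWZ} for sets of terminals. Hasanvand \cite{Has} gives a related statement for Eulerian graphs.

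\begin{lemma} \label{modular}
Let $p\geq 3$ be odd, and let $T_1,\dots,T_s$ be disjoint nonempty vertex sets of a connected graph $G$. Suppose that $|\partial_G(X)|\geq p$ whenever $X$ contains one of these sets and is disjoint from another. Let $a_1,\dots,a_s$ be real numbers with integer sum. Then there is a function $y$, supported on $\bigcup_i T_i$, such that $\|y\|_G\leq 8/p$ and $a_i+y(T_i)\in\mathbb{Z}$ for all $i$.
\end{lemma}
{\it Proof.} If $s\leq 1$, take $y=0$. Otherwise identify each $T_i$ to a vertex $t_i$, delete the loops, and replace each edge by four parallel edges. This graph is Eulerian, and any two of the $t_i$ are joined by $4p$ edge-disjoint paths. By a theorem of Lov\'asz \cite{Lov}, a vertex of an Eulerian graph can be split off completely without changing the local edge-connectivities among the other vertices. We do this for all vertices except $t_1,\dots,t_s$. The result is a $4p$-edge-connected graph $H$ on the $t_i$, whose edges represent edge-disjoint trails of the Eulerian graph.

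Working inwards from the leaves of a spanning tree of $H$, choose a transport $\psi_0$ with values in $[0,1)$ such that $pa_i+\delta\psi_0(t_i)$ is an integer for every $i$. At the root this holds automatically, since these numbers have sum $p\sum_i a_i$. This sum is divisible by $p$. So Theorem \ref{thmLTWZ} gives a transport $\psi_1$ with values $\pm1$ such that $pa_i+\delta(\psi_0+\psi_1)(t_i)\in p\mathbb{Z}$ for every $i$.

Send the values of $\psi_0+\psi_1$ along the corresponding trails, and add up the values on the four copies of each edge. We obtain a transport $\varphi$ on $G$ with $\|\varphi\|_\infty\leq 8$, which is zero on the edges inside each $T_i$. The function $y=\delta\varphi/p$ has the required properties. $\square$

\medskip
The second lemma uses the digit-by-digit rounding of Lov\'asz, Spencer and Vesztergombi \cite{LSV}. Two distributions $\mu,\mu'$ are {\it $\eta$-close} if $\mu-\mu'=\delta\varphi$ for a transport $\varphi$ with $\|\varphi\|_2\leq\eta$. This is a bound on an effective resistance. Such bounds are also used to control cuts in the theory of thin trees, see \cite{AO}.

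\begin{lemma} \label{rounding}
Let a finite family of distributions $\mu_i$ be partitioned into classes, such that any two members of a class are $\eta$-close. Let $u_i$ be real numbers with an integer sum on each class. Then there are $z_i\in\{\lfloor u_i\rfloor,\lceil u_i\rceil\}$ with $\|\sum_i(z_i-u_i)\mu_i\|_G\leq 36\eta$.
\end{lemma}
{\it Proof.} First let all $u_i$ be in $2^{-j}\mathbb{Z}$, where $j\geq 1$. Each class has an even number of indices $i$ with $2^ju_i$ odd. Pair them up within the class. For each pair $(i,i')$ take a transport $\varphi_{ii'}$ with $\delta\varphi_{ii'}=\mu_i-\mu_{i'}$ and $\|\varphi_{ii'}\|_2\leq\eta$. By Theorem \ref{thmK} there are signs with $\|\sum\sigma_{ii'}\varphi_{ii'}\|_\infty\leq 36\eta$. Add $\sigma_{ii'}2^{-j}$ to $u_i$ and subtract it from $u_{i'}$.

Now all numbers are in $2^{-j+1}\mathbb{Z}$, each lies between its original floor and ceiling, and the class sums are unchanged. The function $\sum_i u_i\mu_i$ has changed by at most $36\eta2^{-j}$ in the norm $\|\cdot\|_G$. After $j$ such steps all numbers are integers, and the total change is at most $36\eta$.

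In general, approximate the non-integer $u_i$ by dyadic rationals with the same floors, ceilings and class sums. There are only finitely many possible vectors $z$, so the bound passes to the limit. $\square$

\medskip
The last lemma will supply close distributions. It bounds the number of small eigenvalues by a trace, as Arora, Barak and Steurer \cite{ABS} do for graphs whose small sets expand.

\begin{lemma} \label{spectral}
Let $H$ be a simple graph with $n$ vertices and maximum degree at most 3, not necessarily connected. Let $\rho$ be a positive integer and $\theta=e^{-\rho/4000}$. Suppose that $|\partial_H(Y)|\geq|Y|/4$ for every subset $Y$ of a ball of radius $\rho$. Then there is a set $Z$ of at most $\theta n$ edges with the following property. For every transport $\varphi$ on $H$ which vanishes on $Z$, there is a transport $\psi$ on $H$ with
$$\delta\psi=\delta\varphi \quad\mbox{and}\quad \|\psi\|_2\leq 15\|\delta\varphi\|_2+\theta\|\varphi\|_1.$$
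\end{lemma}
{\it Proof.} The Laplacian $L=\delta\delta^T$ has its eigenvalues in $[0,6]$. Let $f$ be supported on a ball of radius $\rho$. We apply the hypothesis to the level sets of $f^2$, and then the Cauchy--Schwarz inequality, to get
$$\tfrac14\|f\|_2^2\leq\sum_{uv\in E(H)}|f(u)^2-f(v)^2|\leq\langle f,Lf\rangle^{1/2}\,(6\|f\|_2^2)^{1/2}.$$
Hence $\langle f,Lf\rangle\geq\|f\|_2^2/96$. So the principal submatrix of $P=I-L/6$ on any such ball has its eigenvalues in $[0,1-\frac1{576}]$. The entry $P^\rho(v,v)$ can be computed in the submatrix on the ball around $v$. Therefore the trace of $P^\rho$ is at most $n(1-\frac1{576})^\rho$. Since $P$ is positive semidefinite, the number of eigenvalues of $L$ in $[0,\frac1{200}]$ is at most
$$n\left(\frac{1-1/576}{1-1/1200}\right)^\rho\leq\theta^3n.$$

Let $f_i$ be orthonormal eigenvectors for the positive eigenvalues $\lambda_i$ of $L$. The vectors $e_i=\lambda_i^{-1/2}\delta^Tf_i$ form an orthonormal basis of the image of $\delta^T$. Let $\Pi$ be the orthogonal projection onto the span of those $e_i$ with $\lambda_i\leq\frac1{200}$. The squared Euclidean norms of the columns of $\Pi$ add up to its rank, which is at most $\theta^3n$. Let $Z$ be the set of edges whose column has norm larger than $\theta$. Then $|Z|\leq\theta n$.

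Put $\psi=\sum_i\langle\varphi,e_i\rangle e_i$. Then $\varphi-\psi$ is orthogonal to the image of $\delta^T$, so $\delta\psi=\delta\varphi$. Since $\langle\varphi,e_i\rangle=\lambda_i^{-1/2}\langle\delta\varphi,f_i\rangle$, the sum of the terms with $\lambda_i>\frac1{200}$ has norm at most $\sqrt{200}\,\|\delta\varphi\|_2$. The sum of the other terms is $\Pi\varphi$. Its norm is at most $\theta\|\varphi\|_1$, because $\varphi$ vanishes on $Z$. $\square$

\section{Proof of Theorem \ref{main}}

Put $m=\min\{k-1,\lfloor(\log g)/250\rfloor\}$ and $q=2^m$. Thus $k\geq m+1$ and $g\geq q^{250}$. The graph $G$ is bridgeless, so $F_c(G)\leq 6$. By taking $C$ large we may therefore assume that $m$ exceeds any given absolute constant. We will prove that $F_c(G)\leq 4+1200/m$, which implies the theorem.

Fix ${\cal F}_1$ and ${\cal F}_2$ and define tails as in Section 2. For a vertex set $U$ let $N_j(U)$ be the set of vertices at distance at most $j$ from $U$. Then $|N_j(U)|\leq 3\cdot 2^j|U|$. A {\it strip} is a directed path of ${\cal F}_2$ with exactly $q^{13}$ vertices. Every vertex lies in exactly $q^{13}$ strips. Because of the girth, the tails of the vertices of a strip are pairwise disjoint. In particular, each of them meets the strip only in its initial vertex.

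\subsection{Windows and switches}

\begin{claim} \label{windows}
There is a family of strips, called {\em windows}, with pairwise distances larger than $220m$ and with the following property. If the edge preceding each window is deleted from ${\cal F}_2$, then every remaining component is a path with at most $4q^{247}$ vertices.
\end{claim}
{\it Proof.} Divide each circuit of ${\cal F}_2$ into blocks of between $q^{247}$ and $2q^{247}$ consecutive vertices. Each block contains at least $q^{247}/2$ strips. Say that two strips conflict if their distance is at most $220m$. A strip conflicts with at most $3q^{246}$ others. By Haxell's theorem \cite{Hax}, a graph of maximum degree at most $\Delta$ whose vertices are partitioned into sets of size at least $2\Delta$ has an independent transversal. Hence we can choose one strip in each block without conflicts. Each component in the statement then lies within two consecutive blocks. $\square$

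\medskip
We call these components {\it segments}. Each segment begins with a window.

\begin{claim} \label{runs}
There is a coloring $\chi$ which alternates along every segment, such that every strip contains six consecutive $c$-open vertices for each $c\in\{-1,1\}$.
\end{claim}
{\it Proof.} Give each segment one of its two alternating colorings, uniformly and independently at random. Fix a strip $Q$, and consider the edges of ${\cal F}_2$ on the tails of its vertices. No segment meets two of these edges. Otherwise two vertices would be joined by a path in that segment, and also by a path in the union of $Q$ and the tails which uses an edge of ${\cal F}_1$. This would give a circuit of length at most $4q^{247}+q^{13}+4m<g$.

So these edges are colored independently, and each receives a prescribed pair of opposite colors with probability at least $\frac14$. For fixed $c$, the vertices of $Q$ are therefore $c$-open independently, each with probability at least $q^{-2}$. The probability that $Q$ violates the claim is at most
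$$2(1-q^{-12})^{\lfloor q^{13}/6\rfloor}\leq 2e^{-q/7}.$$
This event is determined by the at most $3q^{15}$ segments which meet $N_{2m}(Q)$. A segment is within distance $2m$ of at most $12q^{262}$ strips. Hence each event shares a random choice with at most $36q^{277}$ others. Since $q$ is large, the Local Lemma \cite{EL} shows that all these events can be avoided. $\square$

\medskip
Every monochromatic edge of ${\cal F}_2$ precedes a window. Let $w_1w_2\dots$ be a window which is preceded by such an edge. By Claim \ref{runs} there is $j\geq 1$ such that $w_j$ and $w_{j+1}$ are 1-open and $\chi(w_{j+1})=1$. Reverse the colors of $w_1,\dots,w_j$. This moves the monochromatic edge to $w_jw_{j+1}$, and both of its ends have color 1. Let $\chi_0$ be the coloring obtained by doing this for all such windows, and let $D_0$ be its set of defects.

Let $\cal U$ be a maximal family of strips which have distance larger than $8m$ from each other and from all windows. We call its members {\it switches}. Each switch $U$ lies in a segment. By Claim \ref{runs}, for each $c\in\{-1,1\}$ we can fix five consecutive $c$-open vertices $v_1,\dots,v_5$ of $U$ with colors $c,-c,c,-c,c$. To {\it set $U$ to $c$} means to reverse the colors of $v_2,v_3,v_4$. This creates the monochromatic edges $v_1v_2$ and $v_4v_5$, both of color $c$. Put $D_U^c=\{v_1,v_2,v_4,v_5\}$.

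For $z\in\{-1,0,1\}^{\cal U}$ let $\chi_z$ be obtained from $\chi_0$ by setting each switch $U$ with $z_U\neq0$ to $z_U$. The colorings $\chi_z$ and $\chi$ agree outside the windows and switches. If $x$ lies in a window or a switch, then $x_1,\dots,x_{2m}$ lie in none, and the tails of all such vertices $x$ are disjoint. Hence every $\chi_z$ is admissible.

Next we spread the distributions $\nu_x$ more thinly. For $h\leq 106m$, consider the paths of length $h+1$ which begin with the edge from one of $x_2,x_4,\dots,x_{2m}$ to its successor. They form $m$ disjoint trees and have $m2^h$ distinct last vertices. Let $\nu_{x,h}$ be the uniform distribution on these vertices. Sending the mass down the trees shows that $\nu_x-\nu_{x,h}=\delta\varphi$, where $\|\varphi\|_\infty\leq1/m$ and $\varphi$ is supported on $G[N_{2m+h+1}(\{x\})]$. Put
$$b=\sum_{x\in D_0}\nu_{x,106m}, \qquad \mu_U^c=\frac14\sum_{x\in D_U^c}\nu_{x,m}, \qquad \Lambda=q^{35}.$$
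Each window $W$ contains at most two vertices of $D_0$, and the sets $N_{110m}(W)$ are disjoint. Hence
\begin{equation} \label{bsmall}
0\leq m\,b(v)\leq 2q^{-106}\leq\Lambda^{-3} \quad\mbox{for all } v\in V.
\end{equation}
The distribution $\mu_U^c$ is supported on $N_{4m}(U)$, and these sets are disjoint for distinct switches. Its values are at most $1/q$, so $\|\mu_U^c\|_2\leq q^{-1/2}$.

\begin{claim} \label{approx}
We have $b(V)\in4\mathbb{Z}$, and every $z\in\{-1,0,1\}^{\cal U}$ satisfies
$$\Big\|2\chi_z-b-4\sum_{U:\,z_U\neq0}z_U\mu_U^{z_U}\Big\|_G\leq 1+\frac6m.$$
\end{claim}
{\it Proof.} Apply Lemma \ref{tails} to $\chi_z$, and spread each $\nu_x$ as above. An edge is used in this spreading by at most two defects in windows and at most four defects in switches. This gives the inequality. For $z=0$ it implies $b(V)=2\chi_0(V)$, and $\chi_0(V)$ is even because $|V|$ is even. $\square$

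\medskip
It remains to choose $z$ so that the switches nearly cancel $b$ on every edge-cut.

\subsection{Bad sets}

\begin{claim} \label{many}
Let $X\subseteq V$ with $|\partial_G(X)|\leq\Lambda^{-3}|X|$. Then there are at least $|X|/(2\Lambda)$ switches $U$ with $N_{4m}(U)\subseteq X$.
\end{claim}
{\it Proof.} The {\it cell} of a window or switch $U$ is the union of the strips at distance at most $8m$ from $U$. It contains $N_{8m}(U)$, it induces a connected graph, and it has at most $6q^{34}\leq\Lambda$ vertices. The cells cover $V$, by the maximality of $\cal U$. If $v$ is in the cell of $U$, then $U$ contains a vertex within distance $8m$ of a strip through $v$. There are at most $6q^{21}$ such vertices, and the windows and switches are disjoint. So $v$ lies in at most $\Lambda$ cells.

At least $|X|/\Lambda$ cells meet $X$. A cell which meets $X$ and is not contained in it contains both ends of an edge of $\partial_G(X)$. There are at most $\Lambda|\partial_G(X)|\leq\Lambda^{-2}|X|$ such cells.

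Now consider the windows $W$ inside $X$. The sets $N_{110m}(W)$ are disjoint and connected, and each has at least $q^{110}$ vertices. Each of them is contained in $X$ or contains both ends of an edge of $\partial_G(X)$. So there are at most $2\Lambda^{-3}|X|$ such windows. Thus at least $(\Lambda^{-1}-\Lambda^{-2}-2\Lambda^{-3})|X|$ switches have their cell inside $X$. $\square$

\medskip
Let $p$ be the odd number in $\{m,m+1\}$. A {\it bundle} is a set of $p$ switches whose $2p$ distributions $\mu_U^c$ are pairwise $\frac1m$-close. Fix a maximal family $\cal B$ of pairwise disjoint bundles. Choose a {\it root} $r_U$ in each switch $U$, and let $S$ be the set of roots of the switches in the bundles of $\cal B$.

\begin{definition}
A set $X\subseteq V$ is \textbf{bad} if $m\,b(X)>|\partial_G(X)|+|X\cap S|$.
\end{definition}

\begin{claim} \label{nobad}
There is no bad set.
\end{claim}
{\it Proof.} Suppose that there is one, and let $X$ maximize $m\,b(X)-|\partial_G(X)|-|X\cap S|$. Put $H=G[X]$ and $n=|X|>0$. By (\ref{bsmall}), both $|\partial_G(X)|$ and $|X\cap S|$ are at most $\Lambda^{-3}n$. We will find a further bundle inside $X$.

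Let $Y\subseteq X$ induce a forest. Let $e_1=|\partial_H(Y)|$, and let $e_2$ be the number of edges between $Y$ and $V\setminus X$. Since $G$ is cubic, $e_1+e_2\geq|Y|$. Comparing $X$ with $X\setminus Y$ gives $e_2-e_1\leq m\,b(Y)\leq|Y|/2$. Hence
$$|\partial_H(Y)|\geq|Y|/4.$$
This has two consequences. First, every component of $H$ contains a circuit, and so it has at least $g$ vertices. Second, Lemma \ref{spectral} applies to $H$ with $\rho=\Lambda^3$, because $2\rho+1<g$. Let $Z$ and $\theta=e^{-\Lambda^3/4000}$ be as in that lemma. Put $d=\Lambda^2$. In the rest of this proof, balls and distances refer to $H$, while $N_{4m}(U)$ keeps its meaning.

Call a switch $U$ {\it available} if $N_{4m}(U)\subseteq X$, $r_U\notin S$, and $r_U$ has distance larger than $3d$ from the ends of all edges of $Z$. By Claim \ref{many}, the number of available switches is at least
$$\frac{n}{2\Lambda}-\frac{n}{\Lambda^3}-6\cdot2^{3d}\theta n\geq\frac{n}{3\Lambda}.$$
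Take a maximal set of their roots with pairwise distances larger than $2d$. The balls of radius $d$ around these roots are disjoint, and each has at least $d$ vertices, since $g>d$. So the set has at most $n/d$ members. By maximality, some member $o$ is within distance $2d$ of the roots of at least $d/(3\Lambda)\geq p$ available switches. Select $p$ of these switches.

Let $\mu,\mu'$ be two of their $2p$ distributions. For each selected switch $U$, the set $N_{4m}(U)$ is connected in $H$ and has fewer than $d$ vertices. So $\mu$ and $\mu'$ are supported on the ball of radius $3d$ around $o$. Move $\mu$ to $o$, and from there to $\mu'$, along shortest paths. This gives a transport $\varphi$ on $H$ which vanishes on $Z$ and satisfies $\delta\varphi=\mu-\mu'$ and $\|\varphi\|_1\leq6d$. Lemma \ref{spectral} yields a transport $\psi$ with $\delta\psi=\mu-\mu'$ and
$$\|\psi\|_2\leq30q^{-1/2}+6d\theta\leq 1/m.$$
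We extend $\psi$ by zero to $G$. Thus the selected switches form a bundle. None of their roots is in $S$, which contradicts the maximality of $\cal B$. $\square$

\subsection{Setting the switches}

\begin{claim} \label{integral}
There is a function $w$, supported on $S$, such that $\|w\|_\infty\leq25/m$, $\|b-4w\|_G\leq33/m$, and the sum of $w$ over the roots of each bundle of $\cal B$ is an integer.
\end{claim}
{\it Proof.} Give each edge of $G$ capacity $1/m$ in both directions. Add a source with an arc of capacity $b(v)$ to each vertex $v$, and a sink with an arc of capacity $1/m$ from each vertex of $S$. By Claim \ref{nobad}, every cut between source and sink has capacity at least $b(V)$. The max-flow min-cut theorem gives a function $a$, supported on $S$, with $0\leq a\leq1/m$ and $\|b-a\|_G\leq1/m$.

Let $T_1,\dots,T_s$ be the sets of roots of the bundles of $\cal B$. Suppose that $X$ contains one of them and is disjoint from another. Then both sides of $\partial_G(X)$ have at least $p$ vertices. If one side induces a forest, then $|\partial_G(X)|\geq p$ since $G$ is cubic. Otherwise $|\partial_G(X)|\geq k\geq p$. The numbers $a_i=a(T_i)/4$ have sum $b(V)/4$, which is an integer by Claim \ref{approx}. Let $y$ be given by Lemma \ref{modular}. Then $\|y\|_G\leq8/m$, and hence $\|y\|_\infty\leq24/m$. The function $w=a/4+y$ has the stated properties. $\square$

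\medskip
In the remaining sums, $U$ ranges over the switches in the bundles of $\cal B$. Put $w_U=w(r_U)$. Since $|w_U|<1$, there is $c_U\in\{-1,1\}$ such that $-w_U$ lies between $0$ and $c_U$. Put $\mu_U=\mu_U^{c_U}$. We can move $1_{r_U}$ to $\mu_U$ along a spanning tree of $G[N_{4m}(U)]$, with at most one unit on each edge. These trees are disjoint, so
\begin{equation} \label{move}
\Big\|w-\sum_Uw_U\mu_U\Big\|_G\leq\frac{25}m.
\end{equation}
Apply Lemma \ref{rounding} to the numbers $-w_U$, with the bundles as classes and $\eta=1/m$. We obtain $z_U\in\{0,c_U\}$ with
\begin{equation} \label{round}
\Big\|\sum_U(z_U+w_U)\mu_U\Big\|_G\leq\frac{36}m.
\end{equation}
Put $z_U=0$ for all other switches. By Claim \ref{integral}, (\ref{move}) and (\ref{round}),
$$\Big\|b+4\sum_Uz_U\mu_U\Big\|_G\leq\frac{33+4\cdot25+4\cdot36}{m}=\frac{277}m.$$
Claim \ref{approx} now gives $\|2\chi_z\|_G\leq1+283/m$. By (\ref{criterion}),
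$$F_c(G)\leq\frac{4}{1-283/m}\leq4+\frac{1200}m,$$
and Theorem \ref{main} follows. $\square$

\section{Proof of Theorem \ref{general}}

We first note that a cyclically $s$-edge-connected cubic graph has girth $g\geq s$. Otherwise the vertices outside a shortest circuit induce a forest with at most $g$ leaving edges. This forest has at most $g-2$ vertices, so the graph is too small to contain two disjoint circuits.

Let $G$ be as in Theorem \ref{general} and put $s=\lfloor\sqrt{k/12}\rfloor$. The graph $G$ is bridgeless, so by Seymour's theorem we may assume that $s\geq2$. Call a vertex {\it large} if its degree exceeds $2s$. We construct a cubic graph $G^*$ by replacing each vertex $v$ with a connected graph $B_v$, to which the edges at $v$ are attached. If $v$ is not large, then $B_v$ is a path with $d_G(v)-2$ vertices. If $v$ is large, take a cyclically $s$-edge-connected cubic graph which has $d_G(v)$ edges at pairwise distance at least $s$. It exists because cubic graphs can have arbitrarily large cyclic connectivity, see \cite{NS}. Subdivide each of these edges once to obtain $B_v$. We call the new vertices {\it ports}, and attach one edge of $G$ to each.

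Since $G$ is a contraction of $G^*$, we have $F_c(G)\leq F_c(G^*)$. Hence Theorem \ref{general} follows from Theorem \ref{main}, the remark on the girth, and the next claim.

\begin{claim}
$G^*$ is cyclically $s$-edge-connected.
\end{claim}
{\it Proof.} The graph $G^*$ is connected and has two disjoint circuits, because $G$ has these properties. Suppose that $A_1,A_2$ partition $V(G^*)$, that both contain circuits, and that $j<s$ edges join them.

For each large $v$ choose $i$ such that $V(B_v)\cap A_i$ induces a forest. Call the components of this forest {\it fragments}, and put $v$ into a set $X_{3-i}$. Put any other vertex $v$ into $X_i$ if $V(B_v)\subseteq A_i$, and into a set $Y$ if $B_v$ meets both sides. Then $|Y|\leq j$. A fragment with $t$ vertices other than ports is left by $t+2$ edges of $B_v$, all of which join $A_1$ to $A_2$. Hence $t<s$, and the fragment contains at most one port. In total, at most $j$ ports lie in fragments.

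An edge of $G$ which is in neither $G[X_1]$ nor $G[X_2]$ joins $A_1$ to $A_2$, or ends at a port in a fragment, or has an end in $Y$. There are at most $2j+2sj<4s^2$ such edges. If $G[X_i]$ is a forest, then it has at most $|\partial_G(X_i)|$ edges, since $G$ has minimum degree at least 3. So if both $G[X_1]$ and $G[X_2]$ are forests, then $|E(G)|<12s^2\leq k$. This is impossible, because a cut between two disjoint circuits has at least $k$ edges. We may thus assume that $G[X_1]$ contains a circuit. Since $|\partial_G(X_1)|<k$, the graph $G[X_2\cup Y]$ is a forest.

A circuit in $A_2$ meets no fragment, since a fragment is a tree with at most one port. So it lies in the part of $G^*$ which replaces the forest $G[X_2\cup Y]$, and therefore within a single $B_v$. This vertex $v$ is large and belongs to $X_2$. Extend each edge at $v$ to a path which stays in the forest until it reaches $X_1$. These $d_G(v)>2s$ paths are edge-disjoint and internally disjoint. They lift to edge-disjoint paths of $G^*$ from the ports of $B_v$ to graphs $B_u$ with $u\in X_1$. At most $j$ of them begin or end in a fragment, and all others lead from $A_2$ to $A_1$. Hence $2s<2j$, a contradiction. $\square$

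\end{document}
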